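# A deterministic circuit with provable Kardar–Parisi–Zhang superdiffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fluctuating hydrodynamics predicts Kardar–Parisi–Zhang (KPZ) superdiffusion in one-dimensional systems with one conserved quantity and a curved flux. For deterministic circuits this prediction has rested on simulations. Here we prove it for an explicit brickwork circuit that repeats one reversible gate on sites with finitely many states. The circuit has exactly one local conserved quantity, and in every Gibbs state its integrated current converges to the stationary KPZ fixed point. This gives the dynamical exponent 3/2, the Baik–Rains law, the Prähofer–Spohn correlation function and the predicted superdiffusion constant. The gate is an enlargement of the three-state gate 996 of Kim, Hübner, Garrahan and Doyon.

## Introduction

Fluctuating hydrodynamics describes a many-body system by adding noise to its conservation laws. In one dimension it makes a sharp prediction [2]. With one conserved quantity (CQ) and a curved flux, correlations spread as $t^{2/3}$ with the Prähofer–Spohn shape [3], and the integrated current has the Baik–Rains law [4]. Both are features of one limit process, the KPZ fixed point [5]. These statements are theorems for solvable stochastic models. A closed system, however, must draw all its randomness from its initial condition.

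Kim, Hübner, Garrahan and Doyon [1] proposed reversible brickwork circuits as a simple setting for this question. For their gate $(3,996)$ they found one CQ in a search over bounded ranges and periods, and observed KPZ correlations numerically. Related work covers other three-state automata [6], quantum circuits [7], and solvable initial states of the same gate [8]. There are also lower bounds on superdiffusion [9] and deterministic derivations of diffusion [10,11]. We know of no proof of KPZ scaling for a closed reversible system with finitely many states per site.

One obstacle is entropy. A space-time region of size $T$ depends on $O(T)$ bits of initial data, while a stochastic model uses $O(T^2)$ independent coins there. Exact simulation, which is possible with continuous local variables [10], is therefore ruled out. This raises two questions. (i) Can a circuit make adequate coins for itself without acquiring further CQs? (ii) Do the unavoidable correlations between these coins disappear at the KPZ scale?

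We answer both positively. The coins are read from a tape that performs a walk on an expander, an idea from derandomisation [12]. We then compare the circuit with a totally asymmetric simple exclusion process (TASEP). Such comparisons through Dirichlet forms were introduced by Quastel, Valkó and Sarkar [13], though we use none of their estimates. Our mechanism is geometric: the future is sensitive to rare deep valleys of the height profile, the past is recorded at its peaks, and local errors cannot connect the two. The auxiliary proofs are in the Supplementary Material (SM).

## The circuit

We use the brickwork geometry of Ref. [1] on the infinite chain. Each gate receives one right-moving and one left-moving wire, and emits one of each. They carry

$$\text{right: }(\eta_0,\zeta_0,c,w_0),\qquad \text{left: }(\eta_1,\eta_2,\zeta_1,\zeta_2,w).$$

The trits $\eta_i\in\{0,1,2\}$ hold the charge. The bytes $\zeta_i\in\mathbb F_{256}$ form the *tape*. The *key* is $c=(c_1,c_2,c_3)\in\mathbb Z_{16}\times\mathbb Z_{16}\times\mathbb Z_3$, and $w,w_0\in\mathbb Z_3$ stir it. Both wires have $d=27\cdot2^{16}$ states.

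The gate acts in three steps.

1. Apply rule 996 to $(\eta_1,\eta_2)$:
$$\begin{gathered}00\to00,\quad01\to01,\quad02\to10,\quad10\to12,\quad11\to11,\\ 12\to21,\quad20\to02,\quad21\to20,\quad22\to22.\end{gathered}$$
The left input and right output have type R, and the other two have type L. A *flip* exchanges $0\leftrightarrow2$ on type R and $1\leftrightarrow2$ on type L. Flip the $i$th trit before the rule if the first bit of $\zeta_i$ is 1, and after the rule if its second bit is 1. Call the result $(\eta_1',\eta_2')$.

2. Identify $\mathbb Z_{16}$ with 16 distinct elements of $\mathbb F_{256}$, and set
$$(\zeta_1',\zeta_2')=G_{c_1}(\zeta_1,\zeta_2),\quad(\zeta_0'',\zeta_1'')=G_{c_2}(\zeta_0,\zeta_1'),\quad G_c=\begin{pmatrix}1&c\\c&1+c^2\end{pmatrix}.$$

3. With $e_0,e_1,e_2$ the unit vectors of the key group, emit
$$\text{right: }(\eta_2',\zeta_2',c+e_w,w),\qquad\text{left: }(\eta_0,\eta_1',\zeta_0'',\zeta_1'',w+w_0).$$

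From the output one recovers $w,w_0,c$, then the bytes, then the trits. The gate is thus a permutation of $d^2$ states.

## Conserved quantity and KPZ scaling

A trit of type R is *occupied* if it equals 1, and one of type L if it differs from 0. The register $\eta_0$ has type R. The gate conserves the number $N$ of occupied trits.

**Theorem 1.** *Every CQ with a density of finite range, of any spatial and temporal period, is a multiple of $N$ up to constant and telescoping terms.*

The proof is in SM Sec. D. The Gibbs states are the product measures with weight $z^N$, $z>0$. Types R and L are occupied with probabilities

$$a=\frac z{z+2},\qquad b=\frac{2z}{2z+1}.$$

The density per site, current per step, susceptibility and velocity are

$$\rho=a+\tfrac b2,\quad j=-\tfrac b2,\quad\chi=a(1-a)+\tfrac12b(1-b),\quad v=j'(\rho)=-\Big[1+2\Big(\frac{2z+1}{z+2}\Big)^2\Big]^{-1}.$$

Since $v$ increases with $z$, we have $j''>0$. The predicted superdiffusion constant [1,2] is $\lambda_B=\sqrt{2\chi}\,j''(\rho)$. At $z=1$ it equals $\frac49\sqrt{2/3}$.

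Let $h(X,t)$ be the height function. It vanishes at the origin and increases by the charge on a wire when that wire is crossed to the right. Its mean is $\bar h=\rho X-jt+O(1)$. Let $\mathfrak h$ be the KPZ fixed point started from a two-sided Brownian motion of variance $2|x|$.

**Theorem 2.** *Fix $z>0$, and put $\ell=(\lambda_BT)^{2/3}$ and $\sigma=(\chi\ell/2)^{1/2}$. As $T\to\infty$,*

$$-\sigma^{-1}(h-\bar h)(vtT+x\ell,\;tT)\longrightarrow\mathfrak h(x,t)\tag1$$

*in the sense of finite-dimensional distributions in $x\in\mathbb R$, $t\ge0$.*

The one-point limit is the Baik–Rains law. For the two-point function, let $q$ be the centred charge on a site. For smooth compactly supported $\varphi,\psi$,

$$\frac1\ell\sum_{X,Y}\varphi\Big(\frac X\ell\Big)\psi\Big(\frac{Y-vT}\ell\Big)\langle q(Y,T)q(X,0)\rangle\to\chi\iint\varphi(x)\psi(y)f_{\rm KPZ}(y-x)\,dx\,dy.\tag2$$

Indeed, at each fixed time $h$ is a random walk. After summation by parts, each smeared field is therefore approximated in $L^2$ by finitely many heights, and it has bounded fourth moment. So (1) gives convergence of the covariance, and $f_{\rm KPZ}=\frac14\partial_x^2\operatorname{Var}\mathfrak h(x,1)$ gives (2). This is the scaling form predicted in Ref. [1].

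## An exclusion process inside the circuit

Label the gate at $(X,t)$ by its *row* $s=(t-X)/2$ and *column* $m=(t+X)/2$. Keys travel along rows. Place the registers $(\eta_1,\zeta_1)$ and $(\eta_2,\zeta_2)$ entering gate $(s,m)$ at sites $2m-s$ and $2m-s+1$ of an auxiliary chain. Bond $x$ joins sites $x$ and $x+1$, and is *active* at step $s$ if $x\equiv s\pmod2$.

Row $s$ applies step 1 on the active bonds. It then updates the tape by a layer of $G$'s on the active bonds and a layer on the inactive ones.

Every gate preserves the Gibbs weights. Hence the wires crossing a cut made of a row and a column far to its left are independent. The $w$'s evolve autonomously, and we condition on all of them. The key in row $s$ is then $\xi_s$ plus a known position-dependent offset. The $\xi_s$ are independent, uniform, and independent of the initial trits and tape.

The trits and tape thus form a Markov chain, with transition operator

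$$P_s=R_sU_s.$$

Here $U_s$ is the unitary operator of step 1, and $R_s$ is the preceding tape update averaged over its key. Norms are Gibbs $L^2$ norms. Let $E$ average over the whole tape, and let $Q=1-E$.

**Lemma 1** (SM Sec. A). *For all offsets, $D_s=R_s-E$ satisfies $D_s=QD_sQ$ and $\|D_s\|\le\lambda:=(2+\sqrt2)/4<1$.*

Suppose $R_s$ is replaced by $E$, so that all flips are independent. Rule 996 changes the occupations only when they read $01$, and three of those four inputs give $10$. On tape-independent functions, therefore, $EU_s=\mathcal T_s\Pi$. Here $\Pi$ averages the trits at fixed occupations $n$, and $\mathcal T_s$ is one step of a TASEP: on each active bond, $01\to10$ with probability $p=3/4$.

Define $H$ on bonds by $H(x)-H(x-1)=2n_x-1$, raising $H(x)$ by 2 at each jump. Up to a linear function, $H$ equals $2h$. A pattern $01$ is a *valley* and $10$ is a *peak*. The TASEP update is

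$$H_{s+1}(y)=\min_x[H_s(x)+a_s(x,y)].$$

Here $a_s(x,y)=|x-y|$ for $x\neq y$. On the diagonal, $a_s(y,y)=2\omega_{y,s}$ for active $y$, with independent Bernoulli($p$) coins $\omega$, and $a_s(y,y)=0$ otherwise. Iterating,

$$H_\tau(y)=\min_x[H_0(x)+d_\tau(x,y)].\tag3$$

The matrices $a_s$ are symmetric, so $d_\tau(\cdot,y)$ is itself a TASEP profile started from a wedge. The time reversal of the stationary TASEP is the same process for $-H$.

We use three known facts about this TASEP. It is the discrete Hammersley process with parameter $1/4$, and the $q=0$ stochastic six-vertex model. Its jump times are geometric last-passage times, up to a linear change.

**(K1)** In equilibrium, the height difference along a characteristic over time $\tau$ has variance at most $C\tau^{2/3}$ [14, Theorem 2.3].

**(K2)** Let $\theta=\ln z$ and $\sigma\to\infty$. Suppose finitely many points satisfy $\partial_\theta\bar h/2\sigma^2\to x_k$ and $-\partial_\theta^2\bar h/2\sigma^3\to t_k\ge0$. Then $-(h-\bar h)/\sigma$ at these points converges jointly to $\mathfrak h(x_k,t_k)$ [15]. This is the usual scaling in coordinate-free form. By (K1), the choice of time slices is immaterial.

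**(K3)** Let $x_0$ be the foot of the characteristic through $(y,\tau)$. Add to $d_\tau(\cdot,y)$ the mean equilibrium profile and centre the result. On the scales $|x-x_0|\sim\tau^{2/3}$ and height $\tau^{1/3}$, it converges locally uniformly to a rescaled, inverted parabolic Airy$_2$ process [16]. On compact intervals, the increments of the limit are absolutely continuous with respect to Brownian motion with the equilibrium diffusion constant [17].

The points in (1) satisfy the conditions of (K2), since $2\sigma^2=\chi\ell$ and $2\sigma^3=\chi^2j''T$. It remains to show that the circuit and the TASEP have the same limit.

## Valleys and peaks

For a valley at $x$, let $\nabla_x\phi$ be the change in $\phi$ when $H(x)$ is raised by 2. Let $\nu_x$ be the law with a valley at $x$, Bernoulli($b$) occupations on the two adjacent sites, and equilibrium elsewhere. It is comparable to the equilibrium law conditioned on that valley. Put

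$$\mathcal D(\phi)=\sum_x\int|\nabla_x\phi|^2\,d\nu_x.$$

**Lemma 2** (SM Sec. B). *If $\phi_s=\mathcal T_s\phi_{s+1}$ for two consecutive steps, then $\mathcal D(\phi_s)\le C(L_s+L_{s+1})$, where $L_s=\mathbb E\operatorname{Var}(\phi_{s+1}(H_{s+1})\mid H_s)$.*

The *influence* of a bond is

$$M_\tau(H,x)=\sum_y\mathbb P\big(x\text{ is the unique minimiser in (3)}\mid H_0=H\big).$$

It vanishes unless $x$ is a valley. It is then the expected number of bonds still affected, $\tau$ steps later, by raising $H(x)$.

Call a function *increasing at $x$* if it is nondecreasing in the differences $H(y)-H(x)$. The influence has this property. Write $\operatorname{av}$ for the average over $\tau_0\le\tau<2\tau_0$, and put

$$S_x=\{H:\operatorname{av}M_\tau(H,x)>\varepsilon\}.$$

**Lemma 3** (SM Sec. B). *For arbitrary local functions $\phi_\tau$, the function $\Psi=\operatorname{av}\mathcal T^\tau\phi_\tau$ satisfies*

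$$\sum_x\int_{S_x^c}|\nabla_x\Psi|^2\,d\nu_x\le\varepsilon\operatorname{av}\mathcal D(\phi_\tau).$$

**Lemma 4** (SM Sec. C). *Fix $\varepsilon>0$ and an even $k\ge0$. Let $S_x^{[k]}$ be the set of profiles within uniform distance $k$ of $S_x$. This event is increasing at $x$. Its equilibrium probability, at either parity of time, is at most some $\delta_k(\tau_0)$ that tends to zero as $\tau_0\to\infty$.*

So any function evolved for long enough has its gradient concentrated on rare valleys.

## Proof of KPZ scaling

Fix finitely many points $(y_k,s_k)$ with time differences $O(T)$, and real $\vartheta_k$ with sum zero. We show that the mean of $\exp[iT^{-1/3}\sum_k\vartheta_kH_{s_k}(y_k)]$ differs by $o(1)$ between the circuit and the TASEP. All bounds are uniform in $w$.

We use local functions that acquire a fixed phase when all heights are raised by 2. Their moduli do not depend on the absolute height, so the norms and lemmas above apply. For the TASEP, define

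$$f_s(H)=\mathbb E\Big[\exp\Big(-iT^{-1/3}\sum_{s_k\le s}\vartheta_kH_{s_k}(y_k)\Big)\,\Big|\,H_s=H\Big].$$

Consider the interval between two consecutive observation times, relabelled $[0,\bar s]$. On it $f_{s+1}=EU_s^*f_s$, where $f_{\bar s}$ is taken before the next phase is inserted. It suffices to prove

$$\|(P_0\cdots P_{\bar s-1})^*f_0-f_{\bar s}\|\to0.\tag4$$

The $P_s$ are contractions and inserting a phase is an isometry, so (4) can be iterated over the intervals.

**1. The past is recorded at peaks.** Run the reversed TASEP with the same coins from $H$ and from $H$ lowered at a peak $x$. This bounds the change in $f_s$ by

$$\gamma_s(H,x)=2T^{-1/3}\sum_{s_k\le s}|\vartheta_k|\,\mathbb P\big(x\text{ is the unique optimiser for }(y_k,s_k)\big),$$

which is *decreasing* at $x$. We claim

$$\sum_x\|\gamma_s(\cdot,x)\|^2\le CT^{-2/3},\qquad\sum_{s,x}\|\gamma_s(\cdot,x)\|^2\le C.\tag5$$

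The first bound holds because each probability sums to at most 1 over $x$.

For the second, twice that probability is the gradient of $\mathbb E[H_{s_k}(y_k)\mid H_s]$. Apply Lemma 2 to this function under the reversed TASEP, using the first bound for the first two steps. The losses $L_s$ add up to the mean conditional variance of $H_{s_k}(y_k)$ given the last profile. By (K1) this is at most $CT^{2/3}$.

**2. Expansion in the tape's memory.** Consider sequences $I=(I_s)_{0\le s\le\bar s}$ with $\|I\|^2=\sum_s\|I_s\|^2$. Let $E,Q,D$ act at each time. Put $(\mathcal UI)_s=U_sI_{s+1}$, with value zero at $\bar s$, and

$$\Theta=\sum_{u\ge0}Q\,\mathcal U(E\mathcal U)^u.$$

Call $I$ *admissible* if $I_s=QI_s$ for $s<\bar s$. For such $I$, let $\psi=\sum_{u\ge1}(E\mathcal U)^uI$. Then $\psi=E\mathcal U(\psi+I)$ and $\Theta I=Q\mathcal U(\psi+I)$. Unitarity gives

$$\|\psi_s\|^2+\|(\Theta I)_s\|^2=\|\psi_{s+1}\|^2+\|I_{s+1}\|^2,$$

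so $\|\Theta I\|\le\|I\|$. Likewise, $F_s=QU_{s-1}^*f_{s-1}$, with $F_0=0$, satisfies $\|F\|\le1$.

Take a local $g$ with $\|g\|\le1$, and let $I^g$ equal $g$ at time $\bar s$ and zero otherwise. Expanding each $R_s=E+D_s$ gives

$$\langle f_0,P_0\cdots P_{\bar s-1}g\rangle=\langle f_{\bar s}+F_{\bar s},g\rangle+\sum_{k\ge1}\langle F,(D\Theta)^kI^g\rangle.\tag6$$

The $k$th term is at most $\lambda^k$. We need only show that $\|F_{\bar s}\|$ and each fixed term tend to zero, uniformly in $g$.

**3. Long-lived effects sit in valleys.** Split $\Theta=\Theta^{\rm sh}+\Theta^{\rm lg}$, where

$$\Theta^{\rm lg}I=Q\mathcal U\Psi,\qquad\Psi=\operatorname{av}(E\mathcal U)^\tau\Xi,\qquad\Xi=(E\mathcal U)^2\psi.$$

The $u$th term of $\Theta$ enters $\Theta^{\rm sh}$ with weight $[(2\tau_0+2-u)_+-(\tau_0+2-u)_+]/\tau_0$. This is a difference of two Fejér multipliers. Conjugation by $e^{i\alpha s}$ multiplies the $u$th term by $e^{\pm i\alpha(u+1)}$ and preserves norms and admissibility. Averaging over $\alpha$ against the Fejér kernels gives, for $\tau_0\ge4$ and admissible $I$,

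$$\|\Theta^{\rm sh}I\|\le4\|I\|,\qquad\|\Theta^{\rm lg}I\|\le5\|I\|.$$

Next, $\Xi_s=\mathcal T_s\mathcal T_{s+1}\Pi\psi_{s+2}$. By Lemma 2,

$$\sum_s\mathcal D(\Xi_s)\le C\big(\|Q\mathcal U\psi\|^2+\|Q\mathcal UE\mathcal U\psi\|^2\big)\le C'\|I\|^2.$$

The last step uses $Q\mathcal U\psi=\Theta I-Q\mathcal UI$ and $E\mathcal U\psi=\psi-E\mathcal UI$.

At time $s$, reveal the tape on the active bonds from left to right. Let $Q_x$ be the resulting martingale-difference projections. They are mutually orthogonal, sum to $Q$, and commute with functions of the trits. Define the orthogonal projection

$$\mathcal V=\sum_{x\text{ active}}1_{S_x^{[2]}}\,Q_x,$$

where $S_x$ refers to evolution from time $s+1$.

The function $\Psi_{s+1}$ depends only on heights. So the tape at $x$ affects $U_s\Psi_{s+1}$ only through the jump at $x$. A step changes each height by at most 2. Jensen's inequality and Lemma 3 therefore give

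$$\|(1-\mathcal V)\Theta^{\rm lg}I\|^2\le C\sum_{s,x}\int_{S_x^c}|\nabla_x\Psi_{s+1}|^2\,d\nu_x\le C'\varepsilon\|I\|^2.\tag7$$

**4. Short-lived effects avoid those valleys.** Call $Y=QY$ *shallow* if it is a linear combination of words in $\mathcal U^*,R^*,E$ applied to $f=(f_s)$. The finitely many words and their coefficients must not depend on $T$. The sequences $F$ and $D^*F$ are shallow, and so is $D^*\Theta^{{\rm sh}*}Y$ whenever $Y$ is. We claim

$$\max_s\|Y_s\|^2\le C_YT^{-2/3},\qquad\|Y\|\le C_Y,\qquad\|\mathcal VY\|^2\le C_Y\,\delta_{k_Y}(\tau_0).\tag8$$

It suffices to treat $QZ$ for one word $Z$, containing $\mathcal U^*$ exactly $m$ times. Then $Z_s$ is the conditional mean of $f_{s-m}(\tilde H)$. The profile $\tilde H$ is obtained by undoing $m$ layers, with tape updates or resamplings in between. It has the equilibrium law and lies within $2m$ of the profile at time $s$.

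Resample the tape at $x$, keeping all other randomness fixed. This changes $\tilde H$ only within a distance $r$ of $x$, where $r$ depends on the word. The two profiles are connected by $O(r^2)$ single moves in that window.

Let $\Gamma_x$ be the maximum of $\gamma_{s-m}(\cdot,x')$ over $x'$ in the window and over all occupations in the window. Then

$$\|1_{S_x^{[2]}}Q_xZ_s\|^2\le C\,\mathbb E\big[1_{S_x^{[2m+2]}}(\tilde H)\,\Gamma_x(\tilde H)^2\big]\le C\,\delta_{2m+2}(\tau_0)\,\mathbb E\,\Gamma_x^2.$$

The second inequality is Harris's [18]. The occupations are independent, the event is increasing at $x$, and $\Gamma_x$ is decreasing at $x$.

Every window pattern has probability bounded below, so $\mathbb E\Gamma_x^2\le C\sum_{|x'-x|\le r}\|\gamma_{s-m}(\cdot,x')\|^2$. Summing with (5) proves the last bound in (8). Omitting the indicator proves the other two.

**5. Induction.** We show that for every $k\ge0$ and every shallow $Y$,

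$$\sup_g|\langle Y,\Theta(D\Theta)^kI^g\rangle|\to0\quad\text{as }T\to\infty.\tag9$$

The sequence $I=(D\Theta)^kI^g$ is admissible and has norm at most 1. By (7) and (8), uniformly in $T$,

$$|\langle Y,\Theta^{\rm lg}I\rangle|\le C\sqrt\varepsilon\,\|Y\|+5\|\mathcal VY\|\le C_Y'\big(\sqrt\varepsilon+\delta_{k_Y}(\tau_0)^{1/2}\big).$$

At fixed $\tau_0$, the short part tends to zero. For $k=0$ it involves only $O(\tau_0)$ of the $Y_s$, so (8) applies. For $k\ge1$ it equals $\langle D^*\Theta^{{\rm sh}*}Y,\Theta(D\Theta)^{k-1}I^g\rangle$, so the induction hypothesis applies. Letting $T\to\infty$, then $\tau_0\to\infty$, then $\varepsilon\to0$ proves (9).

With $Y=D^*F$, (9) removes each term of the sum in (6). Also $\|F_{\bar s}\|\to0$ by (8). This proves (4), and with (K2) it proves Theorem 2. ∎

## Outlook

We have derived KPZ fluctuations, with their exact constants, from one reversible gate with a single local CQ. No microscopic parameter is sent to a limit. The tape's correlations need not even be weak, since the proof uses only $\lambda<1$.

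The result has limits. It concerns equilibrium on the infinite chain, or on rings larger than the light cone. The two-point function converges after smearing, and Theorem 1 does not address quasilocal charges. The local dimension is large, and the three-state gate itself remains open. For that gate one would need a substitute for Lemma 1 coming from the trits alone.

## References

[1] S. W. P. Kim, F. Hübner, J. P. Garrahan and B. Doyon, arXiv:2503.08788.

[2] H. Spohn, J. Stat. Phys. **154**, 1191 (2014).

[3] M. Prähofer and H. Spohn, J. Stat. Phys. **115**, 255 (2004).

[4] J. Baik and E. M. Rains, J. Stat. Phys. **100**, 523 (2000).

[5] K. Matetski, J. Quastel and D. Remenik, Acta Math. **227**, 115 (2021).

[6] R. Sharipov et al., *Ergodic behaviors in reversible 3-state cellular automata*, arXiv:2503.16593.

[7] R. Sharipov, U. Duh, S. W. P. Kim and F. Hübner, arXiv:2610.07143.

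[8] F. Hübner and S. W. P. Kim, arXiv:2606.12538.

[9] B. Doyon, J. Stat. Phys. **186**, 25 (2022).

[10] P. Gaspard, J. Stat. Phys. **68**, 673 (1992).

[11] R. Lefevere, arXiv:1211.0608; G. Canestrari, C. Liverani and S. Olla, *Heat equation from a deterministic dynamics* (2023).

[12] M. Ajtai, J. Komlós and E. Szemerédi, STOC 1987; R. Impagliazzo, N. Nisan and A. Wigderson, STOC 1994.

[13] J. Quastel and B. Valkó, Commun. Math. Phys. **273**, 379 (2007); J. Quastel and S. Sarkar, J. Amer. Math. Soc. **36**, 251 (2023).

[14] F. Ciech and N. Georgiou, arXiv:1712.06479.

[15] A. Aggarwal, I. Corwin and M. Hegde, arXiv:2412.18117.

[16] K. Johansson, Commun. Math. Phys. **242**, 277 (2003); D. Dauvergne and B. Virág, *The scaling limit of the longest increasing subsequence* (2021).

[17] I. Corwin and A. Hammond, Invent. Math. **195**, 441 (2014).

[18] T. E. Harris, Proc. Camb. Phil. Soc. **56**, 13 (1960).

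[19] D. Aharonov, I. Arad, Z. Landau and U. Vazirani, STOC 2009.

[20] D. Dauvergne, S. Sarkar and B. Virág, Ann. Probab. **50**, 1947 (2022).

[21] I. V. Denisov, Theory Probab. Appl. **28**, 821 (1984); J.-P. Imhof, J. Appl. Probab. **21**, 500 (1984).

[22] T. Hattori and S. Takesue, Physica D **49**, 295 (1991).

# Supplementary Material

## A. Mixing of the tape

We prove Lemma 1. For each key, the tape update is invertible and linear. It therefore fixes the constants and permutes the nontrivial additive characters, which are labelled by finitely supported sequences in $\mathbb F_{256}$. On labels, a gate acts by the symmetric matrix $G_c$.

Take a nonzero pair $(\alpha,\alpha')$. Its image under $G_c$ has right component $c\alpha+(1+c^2)\alpha'$, which vanishes for at most two values of $c$. Its image under $G_c^{-1}$ has right component $\alpha'-c\alpha$, which vanishes for at most one.

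Follow the rightmost nonzero site of a label through the two staggered layers. It moves strictly right if the gate containing it has nonzero right output in both layers. The coefficients of these two gates are independent and uniform, whatever the offsets. So the site fails to advance with probability at most $1/4$ under the update, and at most $1/8$ under its inverse.

Split the doubly stochastic matrix of $R_s$ into transitions that do not advance this site and those that do. The first part has outgoing sums at most $1/4$ and incoming sums at most 1. The second has incoming sums at most $1/8$ and outgoing sums at most 1. Schur's test gives $\|D_s\|\le\sqrt{1/4}+\sqrt{1/8}=\lambda$. ∎

## B. Gradient estimates

**Proof of Lemma 2.** This is a form of the detectability lemma [19]. Given $H_s$, expand $\phi_{s+1}(H_{s+1})$ orthogonally in the independent coins.

For an active valley $x$, the gradient $\nabla_x\phi_s$ is a constant multiple of the coefficient of $\omega_x$. The active bonds therefore contribute at most $CL_s$ to $\mathcal D(\phi_s)$.

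For an inactive valley $x$, let $\tilde\phi$ be $\phi_{s+1}$ evolved by all gates except those at $x\pm1$. These two gates cannot move $H$. Writing $H^x$ for the raised profile,

$$\nabla_x\phi_s(H)=\nabla_x\tilde\phi(H)+(\phi_s-\tilde\phi)(H^x).$$

The first term is an average of $\nabla_x\phi_{s+1}$, and $x$ is active at step $s+1$. By Jensen's inequality, these terms contribute at most $CL_{s+1}$.

The square of the second term is at most a constant times the variance of $\mathbb E[\phi_{s+1}\mid H^x,\omega_{x-1},\omega_{x+1}]$ over those two coins. Each coin belongs to two such pairs, so these terms contribute at most $CL_s$. ∎

**Proof of Lemma 3.** Evolve $H$ and $H^x$ for one step with the same coins, and write their difference as a sequence of single raises.

- If $x$ is active, they merge with probability $p$. Otherwise one raise remains at $x$.
- If $x$ is inactive, the raise at $x$ remains. The upper profile may also jump at $x+1$ and at $x-1$. We order the raises as $x$, then $x+1$, then $x-1$.

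This defines a nonnegative kernel $\mathcal K$ on pairs (profile, valley) with $\nabla\mathcal T\phi=\mathcal K\nabla\phi$. Applying this identity to half the sum of the heights in a large window gives $\mathcal K^\tau1=M_\tau$.

We claim that $\mathcal K$ carries $\nu=\sum_x\nu_x$ to the corresponding measure at the next time. Recall that in equilibrium a gate maps independent occupations of means $(a,b)$ to independent occupations of means $(b,a)$. Write $B_a,B_b$ for the Bernoulli laws. The values of $a,b,p$ give

$$(1-p)B_b+p(1-b)\delta_0=(1-pb)B_a,\qquad(1-pb)B_a+pb\,\delta_1=B_b.\tag{B1}$$

A raise at a previously inactive bond can only come from that bond. Its two neighbouring sites are unchanged, and all other gates have equilibrium inputs. Its law is therefore the required one.

A raise at a previously active bond $x$, on sites $x$ and $x+1$, has three sources.

1. It comes from $x$ with weight $1-p$. The input at site $x+2$ has law $B_b$, and both neighbouring gates act.
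2. It comes from $x+1$ with weight $p(1-b)$. The input at site $x+2$ is 0, and both neighbouring gates act, by our ordering.
3. It comes from $x-1$ with weight $pb$. Site $x-1$ is then occupied, site $x-2$ retains law $B_b$, and the gate on the right has equilibrium input.

By the first identity in (B1), sources 1 and 2 together give equilibrium inputs, hence equilibrium outputs, with weight $1-pb$. Site $x-1$ then has law $B_a$ and site $x+2$ has law $B_b$. Source 3 has the same law except at site $x-1$. By the second identity, the total at that site is $B_b$. This proves the claim.

Finally, Cauchy–Schwarz gives

$$|\nabla\Psi|^2\le(\operatorname{av}M_\tau)\,\operatorname{av}\mathcal K^\tau|\nabla\phi_\tau|^2.$$

Integrate over $\{\operatorname{av}M_\tau\le\varepsilon\}$ and use the invariance of $\nu$. ∎

## C. Influential valleys are rare

We prove Lemma 4. Let $Z$ be the minimiser in (3) when it is unique. Every event involving $Z$ includes uniqueness.

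*Localisation.* Put $W=H_\tau(y)-H_0(x_0)$. Changing $n_i$, with $H_0(x_0)$ fixed, shifts all heights beyond site $i$ by 2. The response of $W$ has a fixed sign, and has size 2 whenever $Z$ lies beyond $i$. Hence $|\operatorname{Cov}(W,n_i)|\ge c\,\mathbb P(Z\text{ lies beyond }i)$. Bessel's inequality and (K1) give

$$r\,\mathbb P(|Z-x_0|>r)^2\le C\operatorname{Var}W\le C'\tau^{2/3}.\tag{C1}$$

*The profile seen from $Z$ is atypical.* Let $\hat H$ be the centred profile, let $r_i=\lfloor2^{-i}\tau_0^{2/3}\rfloor$, and put

$$\Lambda_J(x)=\frac1J\sum_{i=1}^J2^{i/2}\tau_0^{-1/3}\big[\hat H(x+r_i)-\hat H(x)\big].$$

At a fixed bond, $\Lambda_J$ has mean zero and variance at most $C/J$.

Let $\tau_0\to\infty$ with $\tau/\tau_0$ converging in $[1,2]$. The rescaled $\hat H_0$ tends to a Brownian motion $B$. The rescaled $d_\tau$ tends to the independent process $\mathcal A$ of (K3). By (C1), up to an arbitrarily small probability, we may restrict to a compact interval. There, by absolute continuity, almost sure statements can be checked with $\mathcal A$ an independent copy of $B$.

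As in Ref. [20], write $2B=(B+\mathcal A)+(B-\mathcal A)$. The two terms are independent Brownian motions. The first has a unique interior minimiser, to which the rescaled $Z$ converges. Just to the right of it, that term is locally absolutely continuous with respect to a three-dimensional Bessel process [21].

The ergodic theorem for Brownian scaling now shows that the limit of $\Lambda_J(Z)$ converges almost surely to a constant $2\kappa>0$ as $J\to\infty$. The Bessel term supplies this constant, and the independent term averages to zero. Consequently

$$\lim_{J\to\infty}\limsup_{\tau_0\to\infty}\operatorname{av}\mathbb P(\Lambda_J(Z)\le\kappa)=0.$$

By translation invariance, $\mathbb E[M_\tau(\cdot,x)1_{\Lambda_J(x)\le\kappa}]$ summed over both parities of $x$ equals $\mathbb P(\Lambda_J(Z)\le\kappa)$ summed over both parities of $y$. Also

$$\mathbb P(S_x)\le\frac C{J\kappa^2}+\frac1\varepsilon\operatorname{av}\mathbb E\big[M_\tau1_{\Lambda_J(x)\le\kappa}\big].$$

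Letting $\tau_0\to\infty$ and then $J\to\infty$ gives $\mathbb P(S_x)\to0$.

*The enlarged event is rare.* Obtain $H^\vee$ from $H$ by making every step within distance $r$ of $x$ rise away from $x$. Suppose $H$ has at least $k$ falling steps on each side within that distance. Then $H^\vee-H^\vee(x)\ge H'-H'(x)$ for every $H'$ within $k$ of $H$. So $H\in S_x^{[k]}$ implies $H^\vee\in S_x$, and

$$\mathbb P(S_x^{[k]})\le C^r\,\mathbb P(S_x)+o_{r\to\infty}(1).$$

Let $\tau_0\to\infty$ and then $r\to\infty$. One TASEP step changes heights by at most 2, so the other time parity follows on replacing $k$ by $k+2$.

*It is increasing.* Suppose $H_1$ is within $k$ of $H'\in S_x$, and $H_2\ge H_1$ with equality at $x$. The profile $\max(H',H_2-k)$ is within $k$ of $H_2$. It dominates $H'$ and agrees with it at $x$, so it lies in $S_x$. ∎

## D. Absence of other conserved quantities

We prove Theorem 1, working in the uniform state $z=1$. A local CQ has a local current [22]. It therefore has a potential $\Phi$ on a sublattice $(M\mathbb Z)^2$ of rows and columns, whose increments are local, translation-covariant functions of the trajectory.

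Let $A_s$ be the increment of $\Phi$ along $K$ columns of row $s$. Write $\simeq$ for equality up to an error bounded in $L^2$ as $K\to\infty$. Then $A_s\simeq A_{s'}$ for fixed $s,s'$. For periodic sums of local functions of independent variables, zero variance per column implies bounded variance.

*Trits and tape.* Let $\Omega_s$ be the state of the auxiliary Markov chain. For $s'$ sufficiently below $s$, $A_{s'}$ depends on $w$, $\Omega_s$ and earlier keys. For $s''$ sufficiently above $s$, $A_{s''}$ depends on $w$, $\Omega_s$ and later keys. Given $w$ and $\Omega_s$, these two sets of keys are independent. Hence both sums are $\simeq\bar A_s:=\mathbb E[A_{s''}\mid w,\Omega_s]$, a sum of local functions of $w$ and $\Omega_s$.

It follows that $\bar A_s\simeq R_sU_s\bar A_{s+1}$, with no loss of variance per column. Lemma 1 forces $QU_s\bar A_{s+1}\simeq0$, so $\bar A_s\simeq EU_s\bar A_{s+1}$ for all $s$. We may thus take $\bar A_s$ to depend only on $w$ and the occupations, and to evolve by TASEP without loss of variance per column.

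By Lemma 2 its gradients vanish in the bulk. The effect of adding a particle is then the same at all positions. Being local, it is a constant $\kappa$. So the row sums of $\Phi-\kappa h$ are $\simeq$ sums of local functions of $w$.

*The stirring field.* We have $w_{s+1,m}=w_{s,m}+w_{s,m-1}$. Translation by $M$ rows lengthens the support of every nontrivial character by exactly $M$. The longest characters in a conserved sum cannot cancel, so no nontrivial character occurs.

Thus, after subtracting a linear function, $\Phi-\kappa h$ has row increments with sums bounded in $L^2$. Such increments are differences of a stationary $L^2$ field. Subtract this field too. What remains is constant along rows, so its increments between rows are invariant under translation by $M$ columns.

*Translation along rows is mixing.* In a finite strip of rows, local functions are spanned by products of two factors. One is a character $\alpha=(\alpha_k)$ of the keys in one column. The other is a local function of the trits, tape and $w$'s entering the bottom row, which are independent.

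Two distant products are uncorrelated unless their characters are conjugate and nontrivial. In that case the correlation contains the phase

$$\exp\Big(2\pi i\sum_{k,m}\varphi_k(w_{k,m})\Big),$$

summed over the columns between them. Here $\varphi_k:\mathbb Z_3\to\mathbb R/\mathbb Z$ takes the values $(\alpha_{k,1}/16,\ \alpha_{k,2}/16,\ \alpha_{k,3}/3)$. Since 3 and 16 are coprime, $\varphi_k$ is affine only if $\alpha_k=0$.

Take the highest row $k$ with $\alpha_k\ne0$. If $k>0$, only the term $\varphi_k(w_{k,m})$ involves both $w_{0,m}$ and $w_{0,m-k}$, and it has a nonzero mixed difference. So the phase depends on $w_{0,m}$ for some values of the neighbouring $w$'s. For $k=0$ this is immediate.

Average first over widely spaced $w_{0,m}$. This gives independent factors of modulus at most 1, each smaller than 1 with positive probability. The correlation therefore tends to zero.

*Conclusion.* By mixing, the remaining increments between rows are constant. Hence $\Phi-\kappa h$ is a linear function plus a stationary $L^2$ field. The CQ minus $\kappa N$ then has bounded variance on equal-time intervals, where the sites are independent. Expanding its local density in characters shows that it is a constant plus telescoping terms. ∎
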